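# Sparse Cyclic Codes of Every Length: Balance, Testing and Succinct Representation with Polynomial Bounds

Claude

*Autonomous unpublished manuscript*

## Abstract

Consider a binary cyclic code of odd length with at most $M^t$ codewords, and suppose that every root of its check polynomial other than $1$ has multiplicative order at least $M$. We show that its dual is spanned by the cyclic shifts of one word of weight $t^{O(1)}$, and that the code is locally testable with $t^{O(1)}$ queries. Grigorescu, Kaufman and Sudan proved the first statement for Mersenne prime lengths, with an unspecified dependence on $t$. Our result applies to every primitive binary BCH code.

The proofs rest on a new character sum estimate for linear recurrences over a fixed prime field. If $M$ bounds from below the orders of the characteristic roots and of their ratios, and there are at most $M^t$ solutions, then every stretch of at least $M$ terms of a nonzero solution has bias at most $2M^{-1/t^{O(1)}}$. Earlier sum-product estimates have an exponent that is exponentially small in $t$. We thus obtain cancellation for polynomials over $\mathbb F_{2^n}$ with up to $n^c$ terms, and in every window of length $2^{n^{1-c}}$ of every maximal-length shift register sequence of degree $n$. Our main tools are the polynomial Freiman–Ruzsa theorem and a law of large numbers for medians of subspaces.

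## 1 Introduction

Which symmetries force an error-correcting code to be locally testable, or to have a short description by local constraints? We study this question for codes with few codewords whose only assumed symmetry is the cyclic shift.

Kaufman and Sudan [20] showed that an affine-invariant linear code is locally testable whenever its dual is spanned by the orbit of one low-weight word. Grigorescu, Kaufman and Sudan [16] established this *single orbit property* for the duals of sparse codes, meaning codes with at most $N^t$ words of length $N$, in two cases. The first is affine-invariant codes of length $2^n$ with $n$ prime. The second is cyclic codes whose length is a Mersenne prime. They suggested that the primality assumptions should be unnecessary, and traced them to the available character sum estimates.

For affine-invariant codes the assumption was removed by Kaufman and Lovett [18], and over general alphabets by Ben-Sasson, Ron-Zewi and Sudan [3]. Those arguments use the fact that the monomials in such a code have exponents with few nonzero digits. This is a consequence of translation invariance, and it fails for cyclic codes. Sparse codes of very small bias are known to be testable [17, 19], but for a general cyclic code a bound on the bias is itself the main difficulty.

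Such bounds come from the sum-product method of Bourgain, Glibichuk and Konyagin [10]. It has been extended to sparse polynomials [5], to multilinear sums [6], and to general finite fields [7, 8, 9]. In the published estimates known to us, a sum of length $M$ in a structure of size $M^t$ saves a factor $M^{-\delta}$ with $\delta$ exponentially small in $t$, or smaller. They become trivial once $t$ exceeds a constant multiple of $\log\log M$.

In this work we prove an estimate with $\delta=t^{-O(1)}$ in fixed characteristic. It holds for linear recurrences with any number of irreducible factors, and for incomplete sums (Theorem 4). A polynomial loss in $t$ is unavoidable. We then use it to prove the single orbit property and local testability for cyclic codes of every odd length, with locality polynomial in $t$ (Theorems 3 and 8). Both conclusions remain meaningful when $t$ is a small power of $\log N$, so they reach beyond sparse codes.

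We have not optimized the exponents, which are large. The constants depend on the characteristic, so nothing is claimed for large prime fields. As in [16], the generating word is shown to exist but is not exhibited.

## 2 Definitions and main results

Throughout, $p$ is a fixed prime, $e_p(y)=e^{2\pi iy/p}$, and logarithms and entropies are to base $p$. In statements about codes, $p=2$. The parameters $t\ge2$ and $M>1$ are real. Implied constants, and the constants $B,C,c$, depend only on $p$. The *weight* of a polynomial is its number of nonzero coefficients.

### 2.1 Recurrences, cyclic codes and the single orbit property

Let $h\in\mathbb F_p[x]$ be squarefree with $h(0)\neq0$, and put $R_h=\mathbb F_p[x]/(h)$. A *sequence of $h$* is a sequence $u_i=\Lambda(x^i)$, where $\Lambda:R_h\to\mathbb F_p$ is linear. These are exactly the solutions of the linear recurrence with characteristic polynomial $h$.

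Let $N$ be odd and let $h$ divide $x^N-1$ over $\mathbb F_2$. The words $(u_0,\dots,u_{N-1})$ form a cyclic code $\mathcal C_N(h)$ of dimension $\deg h$. Its dual is the ideal generated by $h$ in $\mathbb F_2[x]/(x^N-1)$. Every binary linear cyclic code of odd length has this form.

**Definition 1 (Separation).** *The polynomial $h$ is $M$-separated if every root of $h$, and every ratio of two distinct roots, has multiplicative order at least $M$.*

**Definition 2 (Single orbit property [16]).** *A cyclic code has the $k$-single orbit property if it is spanned by the cyclic shifts of one word of weight at most $k$.*

### 2.2 Main results

**Theorem 3 (Single orbit property in cyclic codes).** *Let $N$ be odd and $\mathcal C=\mathcal C_N(h)$. Suppose that every root of $h$ other than $1$ has order at least $M$, and that $|\mathcal C|\le M^t$. Then $\mathcal C^\perp$ has the $t^C$-single orbit property.*

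No separation is assumed here. When $N$ is prime we may take $M=N$. In general $M$ cannot be replaced by $N$. For example, take $h=(x^P-1)/(x-1)$ and a multiple $N\ge2^P$ of $P$. Then $|\mathcal C|\le N$, but every generator of the dual has weight at least $P$.

**Theorem 4 (Balance of linear recurrences).** *Let $h\in\mathbb F_p[x]$ be $M$-separated with $p^{\deg h}\le M^t$. For every nonzero sequence $u$ of $h$ and every integer $L\ge M$,*
$$\Big|\frac1L\sum_{i=0}^{L-1}e_p(u_i)\Big|\le 2M^{-1/t^C}.$$

We call the left side the *bias*. Shifts of $u$ are again nonzero sequences of $h$, so the bound holds for every window of length $L$.

The theorem is false for $C<1$. To see this, multiply termwise two binary maximal-length sequences of degrees $n$ and $n+1$. The product has bias about $1/2$ over its period, and satisfies the hypotheses with $M=2^{n/2}$ and $t=2n+2$.

**Corollary 5 (Sparse polynomials).** *Let $q=p^n$, $0<\epsilon\le1$, and $f=\sum_{i=1}^ra_ix^{d_i}$ with $a_i\in\mathbb F_q^*$. Suppose that each of the integers $d_i$ and $d_i-p^jd_{i'}$, where $0\le j<n$ and $(i',j)\ne(i,0)$, has greatest common divisor at most $(q-1)q^{-\epsilon}$ with $q-1$. Then*
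$$\Big|\sum_{x\in\mathbb F_q^*}e_p(\mathrm{Tr}\,f(x))\Big|\le2q^{1-\delta},\qquad \delta=(\epsilon/2r)^{C+1}.$$

This is Theorem 4 for $u_i=\mathrm{Tr}\,f(\omega^i)$, with $\omega$ a generator of $\mathbb F_q^*$, $M=q^\epsilon$ and $t=2r/\epsilon$. It is a quantitative form, for all $n$, of the estimate used as Theorem 13 in [16]. The twists by $p^j$, which do not appear there, are needed: consider $x+x^2$ in characteristic $2$.

**Corollary 6 (Shift registers).** *There is $c>0$ such that, for large $n$, every window of length at least $p^{n^{1-c}}$ in every maximal-length sequence of degree $n$ over $\mathbb F_p$ has bias at most $p^{-\sqrt n}$.*

Indeed, a primitive polynomial of degree $n$ is $p^{n/2}$-separated, because $\gcd(p^j-1,p^n-1)\le p^{n/2}-1$ for $0<j<n$. Take $M=p^{n^{1-c}}$, $t=n^c$ and $c=1/(4C+4)$.

### 2.3 Implications to property testing

**Definition 7.** *A code is $(k,\alpha)$-locally testable if some randomized algorithm making at most $k$ queries accepts every codeword, and rejects every word with probability at least $\alpha$ times its relative distance from the code.*

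**Theorem 8 (Testing cyclic codes).** *Under the hypotheses of Theorem 3, $\mathcal C$ is $(t^C,1/3)$-locally testable.*

This does not follow from Theorem 3 and [20], because the testing theorem of [20] needs the affine group.

### 2.4 Implications to BCH codes

As in [16], let $\mathrm{BCH}(n,t)$ be the dual of the code formed by the traces of polynomials of degree at most $2t$ on $\mathbb F_{2^n}^*$.

**Corollary 9.** *For all positive integers $n$ and $t$, $\mathrm{BCH}(n,t)$ has the $(2t)^{O(1)}$-single orbit property under the cyclic group.*

Put $N=2^n-1$. The claim is trivial if $N\le4t^2$. Otherwise the relevant roots other than $1$ have order at least $N/2t\ge\sqrt N$, and $\mathrm{BCH}(n,t)^\perp$ has dimension at most $nt+1\le6t\log\sqrt N$. So Theorem 3 applies. The weight must be at least $2t+1$, by the BCH bound.

If $N$ is prime, every divisor of $(x^N-1)/(x-1)$ is $N$-separated. Theorem 4 therefore gives the following.

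**Corollary 10.** *There is $c>0$ such that, for large primes $N$, every nonconstant word of every binary cyclic code of length $N$ and dimension at most $(\log N)^{1+c}$ has relative weight within $2^{-\sqrt{\log N}}$ of $1/2$.*

## 3 Overview of techniques

The argument has three steps.

1. We show that a random dilate of a subspace is very unlikely to land near a given subspace, unless the subspace is close to an ideal.
2. We deduce that differences of random dilates gain entropy by a constant *factor*, outside an event of exponentially small probability. Only $O(\log t)$ rounds are then needed to fill the ring, and this gives the character sum estimate.
3. We use the estimate to write every element of $R_h$ as a short sum of powers of $x$. This gives the test. A counting argument and an algebraic identity then give the single generator.

We now state the intermediate results. A *ring* $R$ will always be a finite product of finite fields of characteristic $p$. Subrings contain $1$, and subspaces and dimensions are over $\mathbb F_p$. The function
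$$d(U,W)=\dim(U+W)-\dim(U\cap W)$$
is a metric on subspaces, and multiplication by a unit preserves it.

**Definition 11.** *A random unit $X\in R^*$ is $\ell$-spread if both of the following hold:*

- *its projection to each factor field takes each value with probability at most $p^{-\ell}$;*
- *$\Pr[X\in yR']\le p^{-\ell}$ for every proper subring $R'$ and every unit $y$.*

This property passes to nonzero quotients of $R$. It forces each factor field to have dimension at least $\ell$.

**Theorem 12 (Multilinear estimate).** *Let $\dim R\le t\ell$, and let $X_1,\dots,X_b$ be independent and $\ell$-spread, with $b\ge t^C$. For every nontrivial additive character $\psi$ of $R$,*
$$|\mathbb E\,\psi(X_1\cdots X_b)|\le2p^{-\ell/t^C}.$$

Step 1 is the following lemma.

**Lemma 13 (Non-concentration).** *There is a constant $B\ge3$ with the following property. Let $\ell\ge t^B$ and $\dim R\le t\ell$. Let $g$ be a product of at least $t^B$ independent $\ell$-spread variables. If $H,H_0$ are subspaces and*
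$$\Pr[d(gH,H_0)\le r]\ge p^{-\ell/t^B},$$
*then $d(H,I)\le6r$ for some ideal $I$.*

Here $r$ may be as large as a constant fraction of $\dim R$, and hence far larger than $\ell$. The quotient set argument from sum-product theory [11] handles only small $r$. To reduce to that case we replace $H$ by a median of several of its dilates, in the spirit of the sampling method of Croot and Sisask [13].

That a subspace almost invariant under a *whole group* is near an invariant one is known [1, 21, 23], and Abbe, Sandon, Shashkov and Viazovska [1] combined this with the polynomial Freiman–Ruzsa theorem. We need the conclusion when almost invariance holds only on a rare event.

For Step 2 we measure entropy in all quotients at once.

**Definition 14.** *A random $Z\in R$ is $(a,\theta)$-diffuse if $\Pr[Z\bmod I\in E]\le\theta$ for every ideal $I\ne R$ and every $E\subseteq R/I$ with $|E|\le|R/I|^a$.*

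**Lemma 15 (Flattening).** *There is a constant $0<c\le1/4$ with the following property. Let $R,t,\ell,g$ be as in Lemma 13. Let $Z$ be $(a,\theta)$-diffuse and independent of $g$, where*
$$\gamma:=a(1-a)\ge t^{-B},\qquad p^{-\ell/t^B}\le\theta\le(t\ell)^{-1/c}.$$
*If $Y,Y'$ are independent copies of $Zg$, then $Y-Y'$ is $(a+c\gamma,\theta^c)$-diffuse.*

The passage from flattening to character sums follows the pattern of [6, 10]. Appendix A states the results from additive combinatorics that we use.

## 4 Approximating almost invariant subspaces by ideals

This section proves Lemma 13.

A function $\Phi$ on subspaces is *submodular* if $\Phi(U+U')+\Phi(U\cap U')\le\Phi(U)+\Phi(U')$. Its minimizers are closed under sums, so it has a largest minimizer $U_\Phi$. We use the following comparison principle, due to Topkis [25]. If $\Phi,\Psi$ are submodular and $\Psi-\Phi$ is non-increasing under inclusion, then $U_\Phi\subseteq U_\Psi$. Indeed,
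$$\Psi(U_\Phi+U_\Psi)-\Psi(U_\Psi)\le\Phi(U_\Phi+U_\Psi)-\Phi(U_\Psi)\le\Phi(U_\Phi)-\Phi(U_\Phi\cap U_\Psi)\le0 .$$

For a list $\mathbf H=(H_1,\dots,H_k)$ of subspaces and an integer $s$, define the *median* $W_s(\mathbf H)$ to be the largest minimizer of the submodular function
$$\Phi_s^{\mathbf H}(U)=\sum_{i=1}^k\dim(U+H_i)-s\dim U.$$
Medians commute with invertible linear maps.

**Lemma 16 (Law of large numbers for medians).** *Let $k=8j^2$. Let $\mathbf H,\mathbf H'$ consist of $2k$ independent, identically distributed subspaces, each always within distance $r$ of a fixed subspace $H_0$. Let $s$ be an independent uniform integer in $(3j^2,5j^2]$. Then $d(W_s(\mathbf H),H_0)\le4r$ always, and*
$$\mathbb E\,d\big(W_s(\mathbf H),W_s(\mathbf H')\big)\le136\,r/j.$$

**Proof.** *Location.* Let $k/4\le s\le3k/4$, and put $\tau=s/k$ and $f(U,H)=\dim(U+H)-\tau\dim U$. Then $\Phi_s^{\mathbf H}(U)=\sum_if(U,H_i)$, and
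$$\tfrac14d(U,H)\le f(U,H)-(1-\tau)\dim H\le\tfrac34d(U,H).$$
Comparing $W_s(\mathbf H)$ with $H_0$ gives $\sum_id(W_s(\mathbf H),H_i)\le3kr$. Hence $d(W_s(\mathbf H),H_0)\le4r$.

*Monotonicity.* The comparison principle gives $W_s\subseteq W_{s+1}$. The dimension grows by at most $8r$ as $s$ runs over $[k/4,3k/4]$. So for each fixed list and $1\le a\le j$,
$$\mathbb E_s\,[\dim W_{s+a}-\dim W_{s-a}]\le 2a\cdot8r/(2j^2)=8ar/j^2.\tag{1}$$

Let $\mathbf H^{(i)}$ be $\mathbf H$ with $H_i$ replaced by $H_i'$. Both $\dim(U+H_i')-\dim U$ and $-\dim(U+H_i)$ are non-increasing in $U$, and likewise with $H_i,H_i'$ exchanged. The comparison principle gives
$$W_{s-1}(\mathbf H)\subseteq W_s(\mathbf H^{(i)})\subseteq W_{s+1}(\mathbf H).$$
By (1), $\mathbb E\,d(W_s(\mathbf H^{(i)}),W_s(\mathbf H))\le8r/j^2=64r/k$.

*Stability.* This step is the standard replace-one argument [12]. The function $f(\cdot,H)$ is $1$-Lipschitz for $d$. Exchanging $H_i$ and $H_i'$ therefore gives
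$$\mathbb E f(W_s(\mathbf H),H_i')=\mathbb E f(W_s(\mathbf H^{(i)}),H_i)\le\mathbb E f(W_s(\mathbf H),H_i)+64r/k.$$
Write $U=W_s(\mathbf H)$, $\Phi=\Phi_s^{\mathbf H'}$ and $\Delta=\Phi(U)-\min\Phi$. Summing over $i$, and using that $\mathbf H$ and $\mathbf H'$ have the same law, we get $\mathbb E\Delta\le64r$.

*Near-minimizers.* Put $W^\pm=W_{s\pm j}(\mathbf H')$, so that $W^\pm$ minimizes $\Phi\mp j\dim$. This and submodularity give
$$j\dim\frac{U+W^+}{W^+}\le\Phi(U+W^+)-\Phi(W^+)\le\Phi(U)-\Phi(U\cap W^+)\le\Delta,$$
$$j\dim\frac{W^-}{U\cap W^-}\le\Phi(U\cap W^-)-\Phi(W^-)\le\Phi(U)-\Phi(U+W^-)\le\Delta.$$
Both $U$ and $W_s(\mathbf H')$ lie between $U\cap W^-$ and $U+W^+$. Their distance is thus at most $2\Delta/j+\dim W^+-\dim W^-$. By (1), its expectation is at most $128r/j+8r/j$. ∎

The next lemma treats subspaces that are moved very little.

**Lemma 17.** *Let $\ell\ge4$ and $\dim R\le t\ell$. Suppose that $S\subseteq R^*$ lies in no proper subring, and that its projection to each factor field has at least $p^{\ell/2}$ elements. If $d(W,\lambda W)\le\rho$ for all $\lambda\in S$, then $d(W,I)=O(t^6\rho)$ for some ideal $I$.*

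**Proof.** For $\lambda\in R$ let $\|\lambda\|=\dim(W+\lambda W)-\dim W$. This is the rank of the map $W\to R/W$ given by multiplication by $\lambda$. Hence $\|1\|=0$, and $\|\lambda\pm\mu\|$ and $\|\lambda\mu\|$ are at most $\|\lambda\|+\|\mu\|$. For a unit $\lambda$ we have $\|\lambda^{-1}\|=\|\lambda\|=\frac12d(W,\lambda W)$.

Let $e$ be the idempotent with $eR=\lambda R$. Then $\dim\lambda W=\dim eW$, and $\lambda W\cap W\subseteq eR\cap W=eW\cap W$. So
$$\|e\|\le\|\lambda\|.\tag{2}$$
In particular $\lambda+1-e$ is a unit whose inverse has norm at most $2\|\lambda\|$.

*One factor.* Let $\pi:R\to K$ be the projection to a factor field, and put $V(\sigma)=\{\pi(\lambda):\|\lambda\|\le\sigma\}$. Inverses of nonzero elements of $V(\sigma)$ lie in $V(2\sigma)$. Let $\sigma\ge\rho$ and $V=V(\sigma)$. Then $V$ generates $K$ as a ring. Consider
$$Q=\{(v_1-v_2)/(v_3-v_4):v_i\in V,\ v_3\ne v_4\}\subseteq V(6\sigma).$$

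Suppose that $Q+1\subseteq Q$ and $VQ\subseteq Q$. For every product $w$ of nonzero elements of $V$ we then have $wQ=Q$, so $Q+w=w(Q+1)\subseteq Q$. Hence $Q=K$.

Otherwise there is $y\in V(7\sigma)\setminus Q$. The elements $v+yv'$ with $v,v'\in V$ are then distinct, and they lie in $V(9\sigma)$.

So either $V(9\sigma)=K$ or $|V(9\sigma)|\ge|V(\sigma)|^2$. Start from $|V(\rho)|\ge p^{\ell/2}$ and iterate $\lceil\log_2(2t)\rceil+1$ times. We obtain $\sigma=O(t^4\rho)$ with $V(\sigma)=K$ for every factor. Fix this $\sigma$.

*Two factors.* Let $\pi,\pi'$ be the projections to different factors $K,K'$. Suppose that $\pi(\lambda)=0\iff\pi'(\lambda)=0$ whenever $\|\lambda\|\le3\sigma$. Apply this to $\lambda-\mu$, $\lambda+\mu-\nu$ and $\lambda\mu-\nu$, where $\lambda,\mu,\nu$ have norm at most $\sigma$. It shows that $\{(\pi\lambda,\pi'\lambda):\|\lambda\|\le\sigma\}$ is the graph of a field isomorphism $\phi:K\to K'$. Then $S$ lies in the proper subring $\{\pi'=\phi\circ\pi\}$, a contradiction.

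By (2), there is therefore an idempotent of norm at most $3\sigma$ that is $1$ on one of $K,K'$ and $0$ on the other. Replacing it by its complement if necessary, we may prescribe which.

*All factors.* There are at most $2t$ factors. Products of the idempotents just found show that each primitive idempotent $e_i$ has norm $O(t\sigma)$. Every element of $R$ is $\sum_ie_i\lambda_i$ with $\|\lambda_i\|\le\sigma$. So every element has norm $O(t^6\rho)$.

Finally, let $I$ be the largest minimizer of the submodular function $U\mapsto\sum_{\lambda\in R^*}d(U,\lambda W)$. It is invariant under $R^*$. No factor is $\mathbb F_2$, so $R^*$ spans $R$ and $I$ is an ideal. Moreover
$$|R^*|\,d(I,W)=\sum_\lambda d(I,\lambda W)\le\sum_\lambda d(W,\lambda W)=|R^*|\cdot O(t^6\rho).\qquad∎$$

**Proof of Lemma 13.** Write $g=X_1\cdots X_b$, $m=\dim R$ and $D=\ell/t^B$. Choose an integer $j=O(t^6)$ so large that Lemma 17, applied with $\rho=1632r/j$, gives distance at most $r$. Put $k=8j^2$.

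*Choosing a factor.* Let $(x_1,\dots,x_b)$ have the law of $(X_1,\dots,X_b)$ conditioned on $d(gH,H_0)\le r$. Its Kullback–Leibler divergence from the unconditioned law is at most $D$. Put $g_i=x_1\cdots x_i$ and $z_i=(x_{i+1},\dots,x_b)$. Then
$$\mathbb I(x_i;g_i\mid z_i)=\mathbb H(g_i\mid z_i)-\mathbb H(g_{i-1}\mid z_{i-1}).$$
These terms telescope to $\mathbb H(g_b)\le m$. Fix an $i$ whose term is at most $m/b$, and write $x=x_i$, $y=g_{i-1}$ and $z=z_i$. Thus
$$\mathbb I(x;xy\mid z)\le m/b.\tag{3}$$

For a random variable $T$, let $\mathrm{KL}(x\mid T)$ be the expected divergence of the conditional law of $x$ given $T$ from the law of $X_i$. We have $\mathrm{KL}(x\mid T,T')=\mathrm{KL}(x\mid T)+\mathbb I(x;T'\mid T)$. The $X$'s are independent, so the chain rule gives $\mathrm{KL}(x\mid(x_{i'})_{i'\ne i})\le D$. Hence
$$\mathrm{KL}(x\mid z)+\mathbb I(x;y\mid z)=\mathrm{KL}(x\mid y,z)\le D.\tag{4}$$

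*Sampling.* Given $(x,z)$, draw $y_1,\dots,y_k,y_1',\dots,y_k'$ independently from the conditional law of $y$. Draw $s$ independently, as in Lemma 16. Set
$$T=(s,z,y_1,\dots,y_k,xy_1',\dots,xy_k'),$$
$$W=W_s(y_1H,\dots,y_kH),\qquad W'=W_s(xy_1'H,\dots,xy_k'H).$$
Both $W$ and $W'$ are determined by $T$.

Given $(x,z)$, all the subspaces $y_\nu H$ and $y_\nu'H$ lie within $r$ of $(x_i\cdots x_b)^{-1}H_0$. Since medians commute with multiplication by $x$, Lemma 16 gives
$$d(W,y_1H)\le5r,\qquad\mathbb E\,d(xW,W')\le136r/j.$$
The samples are conditionally independent given $(x,z)$, so (3) and (4) give
$$\mathrm{KL}(x\mid T)\le\mathrm{KL}(x\mid z)+k\,\mathbb I(x;y\mid z)+k\,\mathbb I(x;xy\mid z)\le kD+km/b.$$

*Conclusion.* By Markov's inequality we may fix a value of $T$ for which both the divergence and the conditional expectation of $d(xW,W')$ are at most three times these bounds. The set
$$S_0=\{\lambda\in R^*:d(\lambda W,W')\le816r/j\}$$
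then contains $x$ with conditional probability at least $1/2$. The data processing inequality gives
$$\log\frac1{\Pr[X_i\in S_0]}\le6(kD+km/b)+2\le\ell/2.$$
The last step holds for large $B$, since $k=O(t^{12})$, $m/b\le t\ell/t^B$ and $\ell\ge t^B$.

Pick $\lambda_0\in S_0$ and put $S=\lambda_0^{-1}S_0$. As $X_i$ is $\ell$-spread, $S$ satisfies the hypotheses of Lemma 17 with $\rho=1632r/j$. So $d(W,I)\le r$ for some ideal $I$, and $d(H,I)=d(y_1H,I)\le6r$. ∎

## 5 Proofs of main theorems

### 5.1 Analysis of the character sums

**Proof of Lemma 15.** Suppose the conclusion fails in some quotient. All hypotheses pass to that quotient, so we call it $R$. Put
$$m=\dim R,\qquad r=c\gamma m,\qquad\beta=\theta^c.$$
There is a set $E$ with $|E|\le p^{am+r}$ and $\Pr[Y-Y'\in E]>\beta$.

Since $\ell\le m\le t\ell$, the hypotheses give $2\le t\ell\le1/\beta\le p^r$. So constants and powers of $m$ can be absorbed into $\beta^{-O(1)}$, and this in turn into $p^{O(r)}$. *No implied constant below depends on $c$.*

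*Finding a subspace.* Let $\nu$ be the law of $Y$. Like $Z$, it is $(a,\theta)$-diffuse. So the points with $\nu(y)>p^{-am}$ have total mass at most $\theta\le\beta/8$. The pairs $(y,y')$ with $y-y'\in E$ and $\nu(y)<\beta p^{-am-r}/8$ have mass at most $\beta/8$, and the same holds with $y'$ in place of $y$.

Split the remaining points into $J=O(m)$ classes, on each of which $\nu$ varies by a factor at most $2$. For some two classes $A_1,A_2$, the set
$$\Gamma=\{(y,y')\in A_1\times A_2:y-y'\in E\}$$
has mass at least $\beta/(2J^2)$. It follows that
$$\nu(A_i)\ge\beta^{O(1)},\qquad|\Gamma|\ge\beta^{O(1)}|A_1||A_2|,\qquad p^{am-O(r)}\le|A_i|\le p^{am+O(r)}.$$

Theorem 22, applied to $A_1$ and $-A_2$, gives $A_i'\subseteq A_i$ with $|A_i'|\ge\beta^{O(1)}|A_i|$ and $|A_1'-A_2'|\le p^{am+O(r)}$. By Theorem 23, $|A_1'+A_1'|\le p^{O(r)}|A_1'|$. By Theorem 24, $A_1'$ lies in a union $F$ of $p^{O(r)}$ cosets of a subspace $H$, and
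$$\dim H\le am+O(r),\qquad\beta_1:=\Pr[Zg\in F]\ge\beta^{O(1)}.$$
For $c$ small enough we have $\beta_1^2/2>\beta^{1/c}=\theta$.

*The subspace is near an ideal.* Let $g'$ be an independent copy of $g$. By Cauchy–Schwarz,
$$\mathbb E_{g,g'}\Pr_Z[Z\in g^{-1}F\cap g'^{-1}F]\ge\beta_1^2.$$
So, with probability greater than $\theta$ over $(g,g')$, the inner probability exceeds $\theta$. For such a pair, diffuseness of $Z$ gives $|g^{-1}F\cap g'^{-1}F|>p^{am}$.

This intersection is a union of $p^{O(r)}$ cosets of $g^{-1}H\cap g'^{-1}H$. That subspace therefore has dimension at least $am-O(r)$, and
$$d(gH,g'H)=d(g'^{-1}H,g^{-1}H)=O(r).$$
Fix a suitable $g'$ and apply Lemma 13 with $H_0=g'H$. We obtain an ideal $I$ with $d(H,I)=O(r)$. In particular $\dim I\le am+O(r)$.

*The contradiction.* If $I=R$, then $(1-a)m=O(r)$. If $I\ne R$, the image of $F$ in $R/I$ has size $p^{O(r)}$ and contains $Y\bmod I$ with probability greater than $\theta$. Diffuseness then gives $a(m-\dim I)=O(r)$. In both cases $\gamma m=O(r)=O(c\gamma m)$, which is false for small $c$. ∎

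**Proof of Theorem 12.** The bound is trivial unless $p^{\ell/t^C}>2$. By taking $C$ large, we may thus assume that $\ell$ exceeds any prescribed fixed power of $t$. After passing to a quotient, we may also assume that $\psi$ is trivial on no nonzero ideal. The maps $z\mapsto\psi(wz)$, for $w\in R$, are then all the characters of $R$. Put $m=\dim R$.

Define
$$a_0=\frac1{2t},\qquad a_{i+1}=a_i+ca_i(1-a_i),\qquad\theta_i=p^{-c^i\ell/t^B}.$$
Let $J$ be the first index with $a_J\ge1-1/(2t)$. The ratio $a_i/(1-a_i)$ grows by a factor at least $1+c$ at each step. So $J=O(\log t)$, and both $2^J$ and $c^{-J}$ are $t^{O(1)}$. For $i<J$ we have $a_i(1-a_i)\ge1/(4t)\ge t^{-B}$. We also have $\theta_i\le(t\ell)^{-1/c}$, because $\ell$ is large.

Put $Z_0=X_1$, which is $(a_0,\theta_0)$-diffuse. Given $Z_i$, let $g$ be the product of the next $\lceil t^B\rceil$ variables, and let $Z_{i+1}$ be the difference of two independent copies of $Z_ig$. By Lemma 15, each $Z_i$ with $i\le J$ is $(a_i,\theta_i)$-diffuse.

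Let $w_i$ be the product of the variables not yet used, taken independent of $Z_i$. For large $C$, at least one variable remains in $w_J$. Put $\alpha_i=|\mathbb E\,\psi(Z_iw_i)|$. Cauchy–Schwarz gives
$$\alpha_i^2\le\mathbb E_{w_{i+1}}\big|\mathbb E_{Z_i,g}\,\psi(Z_igw_{i+1})\big|^2=\alpha_{i+1}.$$

The values of $Z_J$ having probability above $p^{-a_Jm}$ have total mass at most $\theta_J$. Let $\nu_0$ be the rest of the law of $Z_J$. Each value of $w_J$ has probability at most $p^{-\ell}$. By Parseval's identity,
$$\mathbb E_{w_J}\Big|\sum_z\nu_0(z)\psi(zw_J)\Big|^2\le p^{-\ell}p^m\sum_z\nu_0(z)^2\le p^{-\ell+(1-a_J)m}\le p^{-\ell/2}.$$
Hence $\alpha_J\le\theta_J+p^{-\ell/4}\le2\theta_J$. Therefore $\alpha_0\le(2\theta_J)^{2^{-J}}\le2p^{-\ell/t^{O(1)}}$. ∎

**Proof of Theorem 4.** Put $M'=\lceil\sqrt M\rceil$ and $\ell=\log M'$, so that $\dim R_h\le2t\ell$. Let $X=x^i$ with $i$ uniform in $\{0,\dots,M'-1\}$. We claim that $X$ is $\ell$-spread.

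The first condition holds because every root has order at least $M$. For the second, suppose $x^i,x^{i'}\in yR'$ with $0<i-i'<M'$. Then $x^{i-i'}\in R'$. As $\omega$ runs over the roots of $h$, the values $\omega^{i-i'}$ are distinct, by separation. So the minimal polynomial of $x^{i-i'}$ has degree $\deg h$, and $R'=R_h$. This proves the claim.

Let $C_0$ be the constant of Theorem 12, and let $\sigma$ be the sum of $b=\lceil(2t)^{C_0}\rceil$ independent copies of the exponent of $X$. For each $i$, apply Theorem 12 to the nontrivial character $z\mapsto e_p(\Lambda(x^iz))$. It gives
$$|\mathbb E_\sigma\, e_p(u_{i+\sigma})|\le2M^{-1/(2(2t)^{C_0})}.$$
Shifting the window by $\sigma\le b\sqrt M$ changes the average by at most $2b\sqrt M/L\le2b/\sqrt M$. So the bias is at most
$$2M^{-1/(2(2t)^{C_0})}+2b/\sqrt M.$$
We may assume $M>2^{t^C}$, since the theorem is otherwise trivial. For $C$ large, each of the two terms is then at most $M^{-1/t^C}$. ∎

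### 5.2 Analysis of the test

From now on $p=2$, and $h,M,t$ are as in Theorem 3. We first remove coincidences among the roots. For a squarefree $f$, let $f_b$ be the squarefree polynomial whose roots are the $b$-th powers of the roots of $f$. The subring $\mathbb F_2[x^b]$ of $R_f$ is isomorphic to $R_{f_b}$.

**Lemma 18.** *Suppose all roots of $f$ have order at least $M_0$, and $2^{\deg f}\le M_0^{t_0}$ with $t_0\ge2$. There is $b\le\sqrt{M_0}$ such that $f_b$ is $M_0^{1/(6t_0)}$-separated, and $R_f$ is spanned over $\mathbb F_2[x^b]$ by at most $2t_0$ powers of $x$.*

**Proof.** Start with $b=1$. While two distinct roots of $f_b$ have a ratio of order $e<M_0^{1/(6t_0)}$, replace $b$ by $be$. Each step strictly shrinks the ring $\mathbb F_2[x^b]$.

During the first $3t_0$ steps we have $b\le\sqrt{M_0}$, so all roots of $f_b$ have order at least $\sqrt{M_0}$. Every nonzero $\mathbb F_2[x^b]$-module then has dimension at least $\frac12\log M_0$. The old ring modulo the new one is such a module. So each of these steps lowers the dimension by at least $\frac12\log M_0$, and the process stops within $2t_0$ steps.

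For the last claim, the modules $\sum_{i<u}x^i\,\mathbb F_2[x^b]$ grow strictly with $u$ until they equal $R_f$. Each increase is at least $\frac12\log M_0$. ∎

Every polynomial to which we apply Theorem 4 below is $M^{1/t^{O(1)}}$-separated and has degree at most $2t\log M$. So there is an absolute constant $C_1$, which we may take large, with the following property. If $\log M\ge t^{C_1}$, then all nonzero sequences of these polynomials have bias at most
$$\beta=M^{-1/t^{C_1}}$$
over a period. Put $k_0=\lceil5t^{C_1+1}\rceil$, so that $\beta^{k_0}\le M^{-5t}$.

If $\log M<t^{C_1}$, then $\deg h<t^{C_1+1}$. In that case $h$ itself proves Theorem 3, and the basis $1,x,\dots,x^{\deg h-1}$ proves the next lemma. So in proving these two statements we assume $\log M\ge t^{C_1}$.

**Lemma 19.** *Every element of $R_h$ is a sum of $t^{O(1)}$ powers of $x$.*

**Proof.** The case $\deg h\le1$ is trivial. Suppose first that $h(1)\ne0$. Take $b$ from Lemma 18, and put $R'=\mathbb F_2[x^b]$. Let $k\ge k_0$. By Fourier inversion, a sum of $k$ independent uniform powers of $x^b$ equals a given element of $R'$ with probability at least
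$$|R'|^{-1}(1-|R'|\beta^k)>0.$$
So every element of $R'$ is a sum of exactly $k$ powers of $x^b$. Every element of $R_h$ is then a sum of at most $2tk_0$ powers of $x$.

If $h=(x+1)h'$, then $R_h=\mathbb F_2\times R_{h'}$. By the above, $0\in R_{h'}$ is a sum of an odd number, at most $k_0+1$, of powers of $x$. In $R_h$ this sum is $(1,0)$, and we add it when needed. ∎

**Proof of Theorem 8.** We reduce to linearity testing, in the spirit of [14, 22]. For each $v\in R_h$ fix a representation $v=\sum_{i\in S_v}x^i$ with $S_v\subseteq\mathbb Z_N$ and $|S_v|\le k=t^{O(1)}$. Given a word $f:\mathbb Z_N\to\mathbb F_2$, put $F(v)=\sum_{i\in S_v}f(i)$.

The tester picks $v,v'\in R_h$ and $i\in\mathbb Z_N$ uniformly, and checks that
$$F(v)+F(v')=F(v+v'),\qquad F(v)+f(i)=F(v+x^i).$$
It makes at most $4k+1$ queries and accepts every codeword.

Suppose it rejects with probability $\eta$. By Theorem 25, $F$ is within distance $\eta$ of a linear map $\Lambda$. With probability at least $1-3\eta$, the second check passes and $F$ agrees with $\Lambda$ at both $v$ and $v+x^i$. In that event $f(i)=\Lambda(x^i)$. So $f$ is within distance $3\eta$ of $\mathcal C$. ∎

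### 5.3 Analysis of the single orbit property

An ideal of $\mathbb F_2[x]/(x^N-1)$ is determined by its zeros among the $N$-th roots of unity. We first find a few sparse polynomials with the right common zeros, and then merge them into one. The first step refines the counting argument of [16].

**Lemma 20.** *Let $f\ne x+1$ be an irreducible factor of $h$. There are five polynomials of weight $t^{O(1)}$ whose common zeros are exactly the roots of $f$.*

**Proof.** Let $\omega$ be a root of $f$, and take $b$ from Lemma 18. Put
$$\alpha=\omega^b,\qquad K=\mathbb F_2(\alpha),\qquad G=\langle\alpha\rangle,\qquad P=|G|,\qquad M_1=M^{1/(6t)}.$$
The minimal polynomial of $\alpha$ is $M_1$-separated, and $M_1<|K|\le M^t$.

Let $k=10k_0+1$, and put $w=\sum_{j=1}^kx^{i_j}$, with the $i_j$ independent and uniform in $\{0,\dots,P-1\}$. Let $\mathcal E$ be the event $w(\alpha)=0$. Fourier inversion shows that $|K|\Pr[\mathcal E]$ is within $M^{-4t}$ of $1$.

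Since $k$ is odd, $w(1)=1$. For $\zeta\in G\setminus\{1\}$ not conjugate to $\alpha$, we bound $\delta(\zeta)=\Pr[w(\zeta)=0\mid\mathcal E]$ in two cases.

*Case 1: $\zeta/\alpha'$ has order at least $\sqrt{M_1}$ for every conjugate $\alpha'$ of $\alpha$.* Let $d$ be the order of $\zeta$. We claim that the sequence $\mathrm{Tr}(a\alpha^i+\eta\zeta^i)$ has bias at most $\beta$ for all $a\in K^*$ and $\eta\in K$.

If $d\le\sqrt{M_1}$, split the indices by their residue modulo $d$. On each class $\zeta^i$ is constant. What remains is a nonzero sequence of the minimal polynomial of $\alpha^d$, which is $\sqrt{M_1}$-separated.

If $d>\sqrt{M_1}$, apply Lemma 18 to the product of the minimal polynomials of $\alpha$ and $\zeta$, with $M_0=\sqrt{M_1}$ and $t_0=24t^2$. Split the indices modulo the resulting $b'\le M_1^{1/4}$. The $b'$-th powers of the conjugates of $\alpha$ are distinct from each other and from the conjugates of $\zeta^{b'}$. So on each class we have a nonzero sequence of a separated polynomial. This proves the claim.

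Now use Fourier inversion over $(a,\eta)\in K^2$, and separate the terms with $a=0$. This gives
$$\Pr[\mathcal E,\ w(\zeta)=0]\le|K|^{-1}\Pr[w(\zeta)=0]+\beta^k\le|K|^{-1}(1/d+M^{-4t}).$$
Hence $\delta(\zeta)\le1.1/d$.

*Case 2: after conjugating $\zeta$, we have $\zeta=\alpha\varepsilon$, where $\varepsilon\in G$ has order $d$ with $3\le d<\sqrt{M_1}$.* Condition on the residues of the $i_j$ modulo $d$. This fixes the values $\varepsilon_j=\varepsilon^{i_j}$. The elements $\alpha^{i_j}$ remain independent, and their nontrivial Fourier coefficients are at most $\beta$ in absolute value, as in Case 1. In particular $\mathcal E$ has conditional probability at most $(1+M^{-4t})/|K|$.

Suppose no value is shared by more than $k-k_0$ of the $\varepsilon_j$. For every $(a,\eta)\ne(0,0)$, at least $k_0$ of the elements $a+\eta\varepsilon_j$ are then nonzero. So the event $w(\alpha)=w(\zeta)=0$ has conditional probability at most $|K|^{-2}+\beta^{k_0}\le2|K|^{-2}$.

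The remaining choices of residues have probability at most
$$\binom k{k_0}d^{-9k_0}\le(11e)^{k_0}d^{-9k_0}\le d^{-5}.$$
Since $|K|>d\sqrt{M_1}$, we again get $\delta(\zeta)\le1.1/d$.

*Three relations.* Take independent copies $w_1,w_2,w_3$ of $w$ conditioned on $\mathcal E$. Up to conjugacy, each case contains at most $d$ elements $\zeta$ for each odd $d\ge3$. So the probability of an unwanted common zero in $G$ is at most
$$2\,(1.1)^3\sum_{d\ge3\text{ odd}}d^{-2}<1.$$
Fix $w_1,w_2,w_3$ whose common zeros in $G$ are exactly the conjugates of $\alpha$.

*Returning to $\omega$.* The minimal polynomial $\sum_jc_jX^j$ of $\omega$ over $K$ has degree at most $2t$. As in Lemma 19, write $c_j=A_j(\alpha)$ with $A_j\in\mathbb F_2[x]$ of weight at most $k_0$. Consider the five polynomials
$$x^{bP}+1,\qquad w_1(x^b),\quad w_2(x^b),\quad w_3(x^b),\qquad\sum_jA_j(x^b)\,x^j.$$
They all vanish at $\omega$. If $\zeta$ is a common zero, the first four show that $\zeta^b$ is conjugate to $\alpha$. After conjugating $\zeta$ we have $\zeta^b=\alpha$. The fifth then shows that $\zeta$ is conjugate to $\omega$. ∎

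The merging step applies to all cyclic codes of odd length, sparse or not. It uses a polynomial of the family studied by Bluher [4].

**Lemma 21.** *Let $N$ be odd, and let $w_1,\dots,w_u\in\mathbb F_2[x]$ have total weight $k$. The ideal that they generate modulo $x^N-1$ is generated by one polynomial of weight $O(k^4)$.*

**Proof.** If some $w_j(1)$ is nonzero, we may assume $\sum_jw_j(1)\ne0$, by listing that $w_j$ twice if necessary. Put $v=\sum_jx^{s_j}w_j$, with the $s_j$ independent and uniform modulo $N$.

Suppose an $N$-th root of unity $\zeta$ of order $d>1$ is not a common zero of the $w_j$. Then $\Pr[v(\zeta)=0]\le1/d$. Since $\sum_{d\ge3}d\cdot d^{-3}<1$, some three choices $v_1,v_2,v_3$ have the same common zeros as the $w_j$ among the $N$-th roots of unity. Each has weight at most $2k$.

Let $\mathbb F_{2^n}$ contain the $N$-th roots of unity. Let $j$ be the largest power of $3$ dividing $n$, and put $q=2^j$. We claim that the form
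$$Q(y,z)=y^{q+1}+yz^q+z^{q+1}$$
vanishes on $\mathbb F_{2^n}^2$ only at $(0,0)$.

Otherwise some $\rho\in\mathbb F_{2^n}^*$ satisfies $\rho^q=\phi(\rho)$, where $\phi(\rho)=1+1/\rho$. The map $\phi$ has order $3$ and commutes with squaring. Iterating $n/j$ times gives $\phi^{n/j}(\rho)=\rho$. Since $3\nmid n/j$, we get $\phi(\rho)=\rho$. So $\rho\in\mathbb F_4\setminus\mathbb F_2$ and $\rho^q=\rho$. This is impossible because $j$ is odd, and the claim follows.

The polynomial $Q(Q(v_1,v_2),v_3)$ therefore vanishes at an $N$-th root of unity exactly when $v_1,v_2,v_3$ all do. Raising to the power $q$ does not change the weight of a polynomial. So this polynomial has weight at most $27(2k)^4$. ∎

**Proof of Theorem 3.** Let $f_1,\dots,f_u$ be the irreducible factors of $h$, so that $u\le t+1$. Let $\mathcal W_j$ be the set of polynomials given by Lemma 20 for $f_j$, or $\{x+1\}$ if $f_j=x+1$. By Lemma 19, the idempotent of $R_h$ belonging to $f_j$ is represented by a polynomial $E_j$ of weight $t^{O(1)}$. Consider
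$$1+\sum_jE_j\qquad\text{and}\qquad E_jw\quad(1\le j\le u,\ w\in\mathcal W_j).$$

These polynomials are multiples of $h$, and their total weight is $t^{O(1)}$. At a common zero $\zeta$, some $E_j(\zeta)$ is nonzero. Then every member of $\mathcal W_j$ vanishes at $\zeta$, so $\zeta$ is a root of $f_j$. Hence these polynomials generate the ideal $(h)=\mathcal C^\perp$. Lemma 21 replaces them by a single generator of weight $t^{O(1)}$. ∎

## References

[1] E. Abbe, C. Sandon, V. Shashkov, M. Viazovska. Polynomial Freiman-Ruzsa, Reed-Muller codes and Shannon capacity. arXiv:2411.13493.

[2] M. Bellare, D. Coppersmith, J. Håstad, M. Kiwi, M. Sudan. Linearity testing in characteristic two. *IEEE Trans. Inform. Theory* 42, 1996.

[3] E. Ben-Sasson, N. Ron-Zewi, M. Sudan. Sparse affine-invariant linear codes are locally testable. FOCS 2012.

[4] A. Bluher. On $x^{q+1}+ax+b$. *Finite Fields Appl.* 10, 2004.

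[5] J. Bourgain. Mordell's exponential sum estimate revisited. *J. Amer. Math. Soc.* 18, 2005.

[6] J. Bourgain. Multilinear exponential sums in prime fields under optimal entropy condition on the sources. *Geom. Funct. Anal.* 18, 2009.

[7] J. Bourgain. On exponential sums in finite fields. In *An Irregular Mind*, Springer, 2010.

[8] J. Bourgain, M.-C. Chang. A Gauss sum estimate in arbitrary finite fields. *C. R. Math. Acad. Sci. Paris* 342, 2006.

[9] J. Bourgain, A. Glibichuk. Exponential sum estimates over a subgroup in an arbitrary finite field. *J. Anal. Math.* 115, 2011.

[10] J. Bourgain, A. Glibichuk, S. Konyagin. Estimates for the number of sums and products and for exponential sums in fields of prime order. *J. London Math. Soc.* 73, 2006.

[11] J. Bourgain, N. Katz, T. Tao. A sum-product estimate in finite fields, and applications. *Geom. Funct. Anal.* 14, 2004.

[12] O. Bousquet, A. Elisseeff. Stability and generalization. *J. Mach. Learn. Res.* 2, 2002.

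[13] E. Croot, O. Sisask. A probabilistic technique for finding almost-periods of convolutions. *Geom. Funct. Anal.* 20, 2010.

[14] P. Gopalan, S. Vadhan, Y. Zhou. Locally testable codes and Cayley graphs. ITCS 2014.

[15] W. T. Gowers, B. Green, F. Manners, T. Tao. Marton's conjecture in abelian groups with bounded torsion. arXiv:2404.02244.

[16] E. Grigorescu, T. Kaufman, M. Sudan. Succinct representation of codes with applications to testing. arXiv:0905.2919.

[17] T. Kaufman, S. Litsyn. Almost orthogonal linear codes are locally testable. FOCS 2005.

[18] T. Kaufman, S. Lovett. New extension of the Weil bound for character sums with applications to coding. FOCS 2011.

[19] T. Kaufman, M. Sudan. Sparse random linear codes are locally decodable and testable. FOCS 2007.

[20] T. Kaufman, M. Sudan. Algebraic property testing: the role of invariance. STOC 2008.

[21] D. Kazhdan, A. Polishchuk. Almost invariant subspaces and operators. arXiv:2107.08085.

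[22] S. Kopparty, S. Saraf. Tolerant linearity testing and locally testable codes. RANDOM 2009.

[23] A. Polishchuk, J. Ryan. Almost invariant elements in modular lattices and subspaces. arXiv:2612.00906.

[24] T. Tao, V. Vu. *Additive Combinatorics*. Cambridge University Press, 2006.

[25] D. Topkis. Minimizing a submodular function on a lattice. *Oper. Res.* 26, 1978.

## A On using results from additive combinatorics

We state the four results used without proof. In the first three, all sets are nonempty subsets of a finite-dimensional vector space over $\mathbb F_p$.

**Theorem 22 (Balog–Szemerédi–Gowers; [24, Theorem 2.29]).** *Let $K,K'\ge1$ and $\Gamma\subseteq A_1\times A_2$. Suppose that $|\Gamma|\ge|A_1||A_2|/K$ and*
$$|\{y+y':(y,y')\in\Gamma\}|\le K'(|A_1||A_2|)^{1/2}.$$
*Then there are $A_i'\subseteq A_i$ with $|A_i'|\ge(2K)^{-O(1)}|A_i|$ and $|A_1'+A_2'|\le(2KK')^{O(1)}(|A_1||A_2|)^{1/2}$.*

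The density of $A_i'$ depends only on $K$, and not on $K'$. This matters in Lemma 15, where $K'$ can be far larger than $1/\theta$.

**Theorem 23 (Plünnecke; [24, Chapter 6]).** *If $|A+A'|\le K|A'|$, then $|A+A|\le K^2|A'|$.*

**Theorem 24 (Polynomial Freiman–Ruzsa; [15, Theorem 1.1]).** *If $|A+A|\le K|A|$, then $A$ is covered by at most $(2K)^{O(p^3)}$ cosets of a subspace of size at most $|A|$.*

**Theorem 25 (Linearity testing; [2]).** *Let $F:\mathbb F_2^m\to\mathbb F_2$. If $F(v)+F(v')\ne F(v+v')$ for an $\eta$ fraction of the pairs $(v,v')$, then $F$ is within relative distance $\eta$ of a linear map.*
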